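\documentclass[english]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\Sol}{\mathcal{S}(F)}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Li}{\mathrm{Li}_2}

\begin{document}

\begin{frontmatter}
\title{Separating Majority from Parity at Depth Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The size of depth-three circuits can be bounded from below by weighting the solutions of CNF formulas: if the weights of a formula add up to at most $1$ and each of them is large, then many formulas are needed to cover a function. At depth three the parity of $n$ bits takes $2^{(1+o(1))\sqrt n}$ gates, and since the recent construction of Lecomte and Ramakrishnan their majority is known to take $2^{\Theta(\sqrt n)}$. The best lower bound for majority was the $2^{0.849\sqrt n}$ of Håstad, Jukna and Pudlák, so it was open which of the two functions is harder. We first define a weighting in which every valuation hands its weight over to a solution chosen by a random ordering. Then we estimate these weights and deduce that majority needs more than $2^{1.01\sqrt n}$ gates: it is strictly harder than parity. For monotone circuits the constant rises to $1.089$. In the other direction we show that $2^{1.69\sqrt n}$ gates suffice. The exact constant remains open.
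\end{abstract}

\begin{keyword}
Depth-Three Circuit \sep Majority \sep Satisfiability \sep Weighting of Solutions
\end{keyword}
\end{frontmatter}

\section{Introduction}

A circuit of depth three is, up to duality, a disjunction of CNF formulas. Such circuits have a special place in complexity theory, because strong enough lower bounds against them would extend to circuits of logarithmic depth (Valiant \cite{Valiant}). Two functions have served as benchmarks: \emph{Parity}, which tells whether the number of ones among $n$ bits is odd, and \emph{Majority}, which tells whether it is at least $n/2$. The switching lemma of Håstad \cite{Hastad} shows that both need $2^{\Omega(\sqrt n)}$ gates. For Parity the matter was closed by Paturi, Pudlák and Zane \cite{PPZ}, who proved that the optimal size is $\Theta(n^{1/4}2^{\sqrt n})$.

Majority was long expected to be the harder of the two. Håstad, Jukna and Pudlák \cite{HJP} proved the lower bound $2^{(c-o(1))\sqrt n}$ with $c=1/\sqrt{\ln 4}=0.849\ldots$, and Gurumukhani et al.\ \cite{GPPST} proposed a route to $2^{\Omega(\sqrt{n\log n})}$. That route was closed by Lecomte and Ramakrishnan \cite{LR}, who built circuits of size $2^{O(\sqrt n)}$ for every symmetric function. (Explicit functions needing $2^{\omega(\sqrt n)}$ gates are now known \cite{OAI}, but they are not symmetric.) Gurumukhani et al.\ \cite[Problem~1.1]{GKPRST} then asked for the smallest $c$ such that Majority has circuits of size $2^{c\sqrt n}$, and they solved the analogous problem for clauses of width $3$. What remains of the old expectation is the inequality $c>1$. The known bounds allowed Majority to be as easy as Parity, or even easier.

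To prove a lower bound one shows that a single formula of the circuit accepts few valuations with about $n/2$ ones. In a solution of a formula computing part of Parity, no variable can be flipped. For Majority this is guaranteed only of the variables at value $1$, which are half of them. This is why the coding lemma of \cite{PPZ} yields only $c\geq 1/\sqrt2$, and why the missing half has to be made up in some other way.

We do so by \emph{weighting} solutions. Boufkhad and Hugel \cite{BH} introduced a scheme for estimating the satisfiability of random constraint satisfaction problems. All valuations, solutions or not, start with weights that add up to $1$. These weights are transferred to solutions, and a conservation argument controls the total. They also relate such weightings to \emph{orderings}, which select the minimal solutions. Our weights can also be written as a transfer, in which a random ordering decides where the weight goes. Two things differ. Conservation is used to bound the total weight from above rather than from below. Moreover the weights need not be computable from the neighbors of a solution, since only lower bounds on them are required.

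\section{Overview of Results}

Our first result is a lower bound on the weight of a solution (theorem \ref{thm:weight}). It rests on three objects:
\begin{enumerate}
\item a \emph{ranking} of the variables, which specifies a valuation together with the solution that receives its weight;
\item a \emph{schedule}, which generates rankings favorable to a given solution and treats its zeros and its ones differently;
\item a \emph{barrier}, which limits the harm done by negative literals.
\end{enumerate}
Weights are defined for arbitrary formulas, without any hypothesis of symmetry or monotonicity.

In theorem \ref{thm:main} we deduce that, for large $n$, every depth-three circuit computing Majority has more than $2^{1.01\sqrt n}$ gates. This improves on \cite{HJP} and decides the comparison with Parity. The same separation holds for every large enough fixed clause width (corollary \ref{cor:width}).

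We complete the picture in two directions:
\begin{itemize}
\item for monotone circuits no barrier is needed, and the constant is at least $\pi/\sqrt{12\ln2}=1.089\ldots$ (theorem \ref{thm:monotone});
\item by tuning the construction of \cite{LR}, every symmetric function has circuits of size $2^{1.69\sqrt n}$ (theorem \ref{thm:upper}).
\end{itemize}
Thus the constant asked for in \cite{GKPRST} lies between $1.01$ and $1.69$. We do not determine it.

Several tools come from the analysis of satisfiability algorithms. Forced variables under a random order, and the bound $1$ on a sum of probabilities over solutions, are those of \cite{PPZ}. Trees of falsified clauses handled by a correlation inequality are due to Paturi, Pudlák, Saks and Zane \cite{PPSZ}. Changing the law of the order at the price of its entropy is an idea of Scheder \cite{Scheder}. Random orders were applied to solutions with the fewest ones in \cite{GPPST}. The adaptive schedules and the barriers below are what we add to them.

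\section{Framework}

Let $X$ be a set of $n$ boolean variables. A \emph{valuation} is a vector $v\in\{0,1\}^X$. Its \emph{zeros} and its \emph{ones} are the variables at value $0$ and $1$, and its \emph{level} $|v|$ is the number of its ones. For $D\subseteq X$, the valuation $v_D$ is obtained from $v$ by flipping the variables of $D$.

A \emph{clause} is a disjunction of literals on distinct variables, and its \emph{width} is their number. We identify a clause with its set of variables when no confusion can arise. A \emph{formula} is a conjunction of clauses; it is \emph{monotone} if all of its literals are positive. A \emph{depth-three circuit} is an OR of ANDs of ORs of literals, or an AND of ORs of ANDs of literals. Fan-in and fan-out are unbounded, and the \emph{size} is the number of gates.

In the rest of the paper $t$ is an integer with $|t-n/2|\leq1$. We call $F$ a \emph{threshold formula} if none of its solutions has level less than $t$. We denote by $\Sol$ the set of its solutions of level exactly $t$.

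\begin{fact}\label{fact:cover}
If Majority has a depth-three circuit of size $M$, then for some $t$ there are at most $M$ threshold formulas, using at most $M$ distinct clauses in all, such that every valuation of level $t$ satisfies one of them. If the circuit is monotone, so are the formulas.
\end{fact}

\begin{proof}
If the output gate is an OR, take the formulas feeding it and $t=\lceil n/2\rceil$. Otherwise exchange ANDs and ORs. The new circuit accepts $v$ iff $|v|>n/2$, and we take $t=\lfloor n/2\rfloor+1$.
\end{proof}

The clauses of a circuit may have any width, but the wide ones are seldom close to being falsified. We express this as follows.

\begin{defn}
Given an integer $k\geq1$, a clause is \emph{narrow} if its width is at most $k$, and \emph{wide} otherwise. Let $j_C(\sigma)$ be the number of literals of $C$ that are true under $\sigma$. We say that $\sigma$ is \emph{$k$-tame} for $F$ if
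\[
\sum_{C\text{ wide clause of }F}k^{-j_C(\sigma)/2}\leq\frac1k\enskip.
\]
\end{defn}

\begin{lem}\label{lem:circuit}
Let $V>0$. Suppose that for all large enough $k$ and $n$, every threshold formula $F$ has at most $2^ne^{-Vn/(2k)}$ $k$-tame elements in $\Sol$. Let $0<c<\sqrt{V/\ln4}$. Then for large $n$, every depth-three circuit computing Majority has size greater than $2^{c\sqrt n}$. The same implication holds for monotone formulas and monotone circuits.
\end{lem}

\begin{proof}
Choose $c'$ with $c<c'<\sqrt{V/\ln4}$ and put $k=\lceil c'\sqrt n\rceil$. Suppose that a circuit has size at most $2^{c\sqrt n}$, and apply fact \ref{fact:cover}. For a uniform valuation $\sigma$ and a wide clause $C$,
\[
\E\,k^{-j_C(\sigma)/2}\leq\left(\frac{1+k^{-1/2}}2\right)^k\leq2^{-k}e^{\sqrt k}\enskip.
\]
We sum over all the wide clauses and use Markov's inequality. The proportion of valuations that fail to be $k$-tame for some formula is at most $k\,2^{c\sqrt n-k}e^{\sqrt k}$, which is less than $1/(2n)$ for large $n$. There are at least $2^n/n$ valuations of level $t$, so at least $2^n/(2n)$ of them are $k$-tame for all the formulas. Each of them satisfies some formula, whence
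\[
\frac{2^n}{2n}\leq2^{c\sqrt n}\cdot2^ne^{-Vn/(2k)}\enskip.
\]
But $V/(c'\ln4)>c'$, so $e^{Vn/(2k)}\geq2^{c'\sqrt n}$ for large $n$. This is a contradiction.
\end{proof}

On this scale the bound of \cite{HJP} corresponds to $V=1$, and Parity to $V=\ln4=1.386\ldots$ Our goal is to go beyond the latter value.

\section{Weighting of Solutions}

We fix a threshold formula $F$ and an integer $k$. Every valuation starts with the weight $2^{-n}$. We first describe where this weight goes, and then estimate how much of it reaches a given element of $\Sol$.

\subsection{Rankings}

\begin{defn}
A \emph{ranking} is a map $\rho:X\to[0,k]\cup\{\infty\}$ whose finite values are distinct. Its \emph{valuation} $v_\rho$ gives the value $1$ exactly to the variables of rank $\infty$.

A \emph{candidate} for $\rho$ is an element of $\Sol$ that gives the value $1$ to all the variables of rank $\infty$. Given two distinct candidates, consider the variable of largest rank on which they differ; the candidate in which it is a zero \emph{precedes} the other one. This is a lexicographic order, hence a total one. Its least element, if there is any candidate, is \emph{elected} by $\rho$.
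\end{defn}

Let $\lambda$ be the measure on $[0,k]\cup\{\infty\}$ that is uniform of mass $1$ on $[0,k]$ and has an atom of mass $1$ at $\infty$. Let $\nu$ be the product measure $\lambda^X$. Ties between finite ranks are negligible, and the rankings with a given valuation have $\nu$-measure $1$.

\begin{defn}
The \emph{transfer} from a valuation $v$ to $\sigma\in\Sol$ and the \emph{weight} of $\sigma$ are
\begin{eqnarray*}
T_{v\to\sigma} & = & 2^{-n}\,\nu\{\rho:\ v_\rho=v\text{ and }\rho\text{ elects }\sigma\}\enskip;\\
W_F(\sigma) & = & \sum_{v\in\{0,1\}^X}T_{v\to\sigma}\enskip.
\end{eqnarray*}
\end{defn}

\begin{lem}[Conservation]\label{lem:conservation}
$\sum_{\sigma\in\Sol}W_F(\sigma)\leq1$.
\end{lem}

\begin{proof}
A ranking elects at most one solution, so $\sum_\sigma T_{v\to\sigma}\leq2^{-n}$ for every $v$. It remains to sum over $v$.
\end{proof}

\paragraph*{Example}
Take $F=x\vee y$ and $t=1$. The valuations $10$ and $01$ keep their own weight $1/4$. The weight of $00$ is shared equally between them, and that of $11$ is lost. Each of the two elements of $\Sol$ thus has weight $3/8$.

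\subsection{Forced Variables}

From now on $\sigma\in\Sol$ is fixed, and zeros and ones are those of $\sigma$.

\begin{defn}
Let $H\subseteq X$ be a set of variables, which we think of as \emph{hidden}. A one $x$ is \emph{forced given $H$} if there is no $\tau\in\Sol$ that has $\tau(x)=0$ and agrees with $\sigma$ outside $H\cup\{x\}$.
\end{defn}

Every one is forced given the empty set, and a one that is forced given $H$ is forced given any subset of $H$. For a ranking $\rho$ we write $H_s(\rho)=\{y:\rho(y)<s\}$.

\begin{lem}\label{lem:elected}
Suppose that every zero has a finite rank, and that every one $x$ of finite rank is forced given $H_{\rho(x)}(\rho)$. Then $\rho$ elects $\sigma$.
\end{lem}

\begin{proof}
By the first hypothesis $\sigma$ is a candidate. Let $\tau$ be another candidate, and let $x$ be the variable of largest rank on which they differ. This rank is finite, and $\tau$ agrees with $\sigma$ outside $H_{\rho(x)}(\rho)\cup\{x\}$. If $x$ were a one of $\sigma$, it would not be forced. So $\sigma(x)=0$, and $\sigma$ precedes $\tau$.
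\end{proof}

\subsection{Schedules}

We now produce many rankings that satisfy lemma \ref{lem:elected}, by hiding variables in increasing order of rank. Each forced one offers a choice, since it may be hidden or not, and choices increase the weight. Each hidden zero may end the forcing of some ones. It therefore pays to delay the zeros, although this has a cost.

\begin{defn}
A \emph{schedule} consists of a horizon $L>0$, a continuous function $g:[0,L]\to(0,1]$ and a number $r\in(0,1]$. These are the rates at which zeros and forced ones are hidden. We put $G(s)=\int_0^sg$ and $w=r(1-\ln r)$. The \emph{cost} and the \emph{value} of the schedule are
\begin{equation}\label{eq:value}
K=\int_0^L(g\ln g-g+1)\,ds\enskip,\qquad V=w\int_0^Le^{-G(s)}\,ds-K\enskip.
\end{equation}
\end{defn}

For $G,R\geq0$, let $H(G,R)$ be the random set that contains each zero with probability $1-e^{-G/k}$ and each one with probability $1-e^{-R/k}$, independently. We denote by $\pi_x(G,R)$ the probability that the one $x$ is forced given $H(G,R)$.

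\begin{lem}[Schedule lemma]\label{lem:schedule}
For every schedule and every $k\geq2L$,
\[
\ln\left(2^nW_F(\sigma)\right)\geq\frac{we^{-L/k}}k\sum_{x\text{ one}}\int_0^L\pi_x(G(s),rs)\,ds-\frac{(n-t)K}k-O\left(\frac n{k^2}\right)\enskip,
\]
where the implied constant depends on the schedule only.
\end{lem}

\begin{proof}
We build a random ranking that elects $\sigma$ and compute its entropy.
\begin{enumerate}
\item \emph{Clocks.} Each variable $y$ receives an independent clock $\xi_y$. The clock of a zero has, with respect to $\lambda$, the density
\[
p_0(s)=\begin{cases}
g(s)\,e^{-G(s)/k} & \text{if }0\leq s\leq L\enskip;\\
e^{-G(L)/k}/(1-L/k) & \text{if }L<s\leq k\enskip.
\end{cases}
\]
The clock of a one has density $re^{-rs/k}$ on $[0,L]$, and equals $\infty$ with the remaining probability. For $s\leq L$, the set $\{y:\xi_y<s\}$ has the law of $H(G(s),rs)$.

\item \emph{Ranking.} We scan the finite clocks in increasing order. A zero $y$ gets the rank $\xi_y$. A one $x$ gets the rank $\xi_x$ if it is forced given the variables that have received a finite rank before it. All the other ones get the rank $\infty$.

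The outcome $\rho$ belongs to the set $\mathcal A$ of rankings that satisfy the hypotheses of lemma \ref{lem:elected} and give to no one a rank in $(L,k]$. Hence $2^nW_F(\sigma)\geq\nu(\mathcal A)$.

\item \emph{Density.} For a ranking $\rho$ and a one $x$, the times $s\in[0,L]$ at which $x$ is forced given $H_s(\rho)$ form an interval $[0,d_x(\rho)]$. We call $d_x(\rho)$ the \emph{deadline} of $x$.

Let $\rho\in\mathcal A$. By induction along the scan, the outcome is $\rho$ iff $\xi_y=\rho(y)$ for every $y$ of finite rank and $\xi_x>d_x(\rho)$ for every $x$ of rank $\infty$. So the outcome has, with respect to $\nu$, the following density on $\mathcal A$:
\[
p(\rho)=\prod_{y\text{ zero}}p_0(\rho(y))\prod_{x\text{ one}}p_x(\rho)\enskip,\qquad
p_x(\rho)=\begin{cases}
re^{-r\rho(x)/k} & \text{if }\rho(x)<\infty\enskip;\\
e^{-rd_x(\rho)/k} & \text{otherwise}\enskip.
\end{cases}
\]
By Jensen's inequality, $\ln\nu(\mathcal A)=\ln\E[1/p(\rho)]\geq\E[-\ln p(\rho)]$.

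\item \emph{Zeros.} Expanding the exponentials gives, for each zero $y$,
\[
\E[-\ln p_0(\xi_y)]=-\frac1k\int_0^Lg\ln g\,ds+\frac{G(L)-L}k+O(k^{-2})=-\frac Kk+O(k^{-2})\enskip.
\]

\item \emph{Ones.} Let $x$ be a one, and let $d$ be its deadline in the ranking obtained when $\xi_x$ is replaced by $\infty$. Then $d$ is independent of $\xi_x$. The two scans coincide before time $\xi_x$, so $x$ gets a finite rank iff $\xi_x\leq d$. If it does not, the scans coincide throughout and $d_x(\rho)=d$. Therefore
\[
-\ln p_x(\rho)=-\boldsymbol1_{\xi_x\leq d}\ln r+\frac rk\min(\xi_x,d)\enskip.
\]
Given $d$, the expectation of this quantity is
\[
(1-\ln r)\left(1-e^{-rd/k}\right)=\frac wk\int_0^de^{-rs/k}\,ds\geq\frac{we^{-L/k}}k\,d\enskip.
\]
In either scan, the variables of rank less than $s$ have a clock less than $s$. Hence $\Pr[d\geq s]\geq\pi_x(G(s),rs)$ for $s\leq L$, and $\E d\geq\int_0^L\pi_x(G(s),rs)\,ds$.
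\end{enumerate}
Adding the contributions of the $n-t$ zeros and of the ones proves the lemma.
\end{proof}

\subsection{Barriers}

It remains to bound $\pi_x$. Flipping a one $x$ falsifies some clause, and if no other variable of that clause is hidden then $x$ is forced. This is enough for monotone formulas. In general the clause contains other ones, which our schedules hide faster than zeros at the start. However, flipping such a one takes us still further below level $t$, so another clause is falsified. To reach a solution, every flipped one has to be compensated by a flipped zero. Barriers keep track of this balance.

\begin{defn}
A \emph{barrier} for $(G,R)$ is a sequence $(f_h)_{h\geq0}$ in $[0,1]$ such that $f_0=1$ and, for all $h\geq1$,
\begin{equation}\label{eq:barrier}
f_h\geq1-\exp\left(-\max\left(Gf_{h-1},\,Rf_{h+1}\right)\right)\enskip.
\end{equation}
\end{defn}

\begin{lem}\label{lem:tree}
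Suppose that $\sigma$ is $k$-tame, and let $x$ be a one. There are integers $a_x,b_x\geq0$ with $a_x+b_x\leq k$ such that, for all $G,R\in[0,\sqrt k]$ and every barrier $(f_h)$ for $(G,R)$,
\[
\pi_x(G,R)\geq\exp\left(-\frac{a_xG+b_xRf_2}k\right)-\frac1{\sqrt k}\enskip.
\]
If $F$ is monotone, then $b_x=0$.
\end{lem}

\begin{proof}
The \emph{height} of a set $D\subseteq X$ is $h(D)=t-|\sigma_D|$. Adding a one to $D$ raises its height by $1$, and adding a zero lowers it by $1$. If $h(D)\geq1$, then $\sigma_D$ falsifies some clause of $F$. If it falsifies a narrow clause, we choose one and call it $C_D$. These choices do not depend on $G$ or $R$.

Let $H=H(G,R)$. For every $D$ with $h(D)\geq0$ we define an event $B_D$, by downward induction on $|D|$:
\begin{itemize}
\item if $h(D)=0$, then $B_D$ is the sure event;
\item if $h(D)\geq1$ and $C_D$ is not defined, then $B_D$ is empty;
\item otherwise $B_D=\bigcup_{y\in C_D\setminus D}\left(\{y\in H\}\cap B_{D\cup\{y\}}\right)$.
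\end{itemize}
Each $B_D$ is increasing in $H$ and depends on $H\setminus D$ only. Let also $E$ be the event that $\sigma_D$ falsifies a wide clause for some $D\subseteq H\cup\{x\}$.
\begin{enumerate}
\item \emph{If $x$ is not forced given $H$, then $B_{\{x\}}$ or $E$ holds.} Suppose that $E$ fails, and let $\sigma_{D'}\in\Sol$ with $x\in D'\subseteq H\cup\{x\}$. We show by downward induction that $B_D$ holds whenever $x\in D\subseteq D'$ and $h(D)\geq0$.

This is clear if $h(D)=0$. Otherwise $\sigma_D$ falsifies a clause, which must be narrow, so $C_D$ is defined. Since $\sigma_{D'}$ satisfies $C_D$, this clause contains some $y\in D'\setminus D$. Then $y\in H$ and $h(D\cup\{y\})\geq0$, so $B_{D\cup\{y\}}$ holds, and so does $B_D$.

\item \emph{$\Pr[E]\leq k^{-1/2}$.} A wide clause $C$ can be falsified in this way only if the variables of its $j_C(\sigma)\geq1$ true literals all lie in $H\cup\{x\}$. Each variable lies in $H$ with probability at most $k^{-1/2}$. Hence $\Pr[E]\leq\sum_Ck^{-(j_C(\sigma)-1)/2}\leq k^{-1/2}$, by tameness.

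\item \emph{$\Pr[B_D]\leq f_{h(D)}$.} We use downward induction again, and only the third case of the definition needs a proof. Put $h=h(D)$, and let $C_D\setminus D$ consist of $a$ zeros and $b$ ones, so that $a+b\leq k$.

The events $\{y\in H\}$ and $B_{D\cup\{y\}}$ are independent. By Harris' inequality \cite{Harris}, decreasing events of a product measure are positively correlated. Thus
\begin{eqnarray}
1-\Pr[B_D] & \geq & \left(1-(1-e^{-G/k})f_{h-1}\right)^a\left(1-(1-e^{-R/k})f_{h+1}\right)^b\nonumber\\
& \geq & \exp\left(-\frac{aGf_{h-1}+bRf_{h+1}}k\right)\enskip.\label{eq:step}
\end{eqnarray}
The second line uses $1-f+fe^{-u}\geq e^{-fu}$ for $f\in[0,1]$, which follows from convexity. By equation \ref{eq:barrier}, the last expression is at least $1-f_h$.
\end{enumerate}
Let $a_x$ and $b_x$ be the numbers $a$ and $b$ for $D=\{x\}$, or $0$ if $C_{\{x\}}$ is not defined. Since $h(\{x\})=1$, equation \ref{eq:step} and the first two items give the bound. A monotone clause falsified by $\sigma_{\{x\}}$ contains no one other than $x$, so $b_x=0$ for monotone formulas.
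\end{proof}

We shall need three kinds of barriers.

\begin{lem}\label{lem:barriers}
There is a barrier for $(G,R)$ such that:
\begin{enumerate}
\item $Rf_2=RG(1-e^{-G})$, if $G\leq1$ and $RG\leq1$;
\item $Rf_2\leq P$, if $P\geq G$ and $P\geq R(1-e^{-P})$;
\item $Rf_2=R$, in every case.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case take $f_h=(1-e^{-G})G^{h-1}$ for $h\geq1$. For $h=1$ we have $Rf_2\leq1-e^{-G}\leq G$, so equation \ref{eq:barrier} is an equality. For $h\geq2$ we have $Gf_{h-1}=f_h$ and $Rf_{h+1}\leq f_h$, and we conclude with $1-e^{-f_h}\leq f_h$.

In the second case take $f_h=1-e^{-P}$ for $h\geq1$; both terms of the maximum are then at most $P$. In the third case take $f_h=1$.
\end{proof}

\subsection{Weight of a Tame Solution}

At time $s$, a zero in the clause of $x$ does the harm $G(s)$ and a one does the harm $rsf_2$. The clause is the same at all times, so these two quantities need to be compared only on average.

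\begin{defn}
A schedule is \emph{safe} if there is a bounded measurable function $N$ on $[0,L]$ such that:
\begin{enumerate}
\item for every $s$, some barrier for $(G(s),rs)$ satisfies $rsf_2\leq N(s)$;
\item $\int_0^Le^{-G(s)}N(s)\,ds\leq\int_0^Le^{-G(s)}G(s)\,ds$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:weight}
Fix a schedule of value $V$ and a number $V'<V$. The following holds for all large enough $k$ and $n$. Let $F$ be a threshold formula, and suppose that the schedule is safe or that $F$ is monotone. Then every $k$-tame $\sigma\in\Sol$ satisfies
\[
W_F(\sigma)\geq2^{-n}e^{V'n/(2k)}\enskip.
\]
Consequently $\Sol$ has at most $2^ne^{-V'n/(2k)}$ $k$-tame elements.
\end{thm}

\begin{proof}
We may assume $\sqrt k\geq L$, so that lemma \ref{lem:tree} applies at all times $s\leq L$. Suppose first that the schedule is safe. Let $x$ be a one and put $\beta=b_x/k$. Since $a_x/k\leq1-\beta$,
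\[
\pi_x(G(s),rs)+k^{-1/2}\geq e^{-G(s)}e^{\beta(G(s)-N(s))}\geq e^{-G(s)}\left(1+\beta\,(G(s)-N(s))\right)\enskip.
\]
The number $\beta\geq0$ does not depend on $s$, so integration gives
\[
\int_0^L\pi_x(G(s),rs)\,ds\geq\int_0^Le^{-G(s)}\,ds-Lk^{-1/2}\enskip.
\]
If $F$ is monotone, the same inequality follows directly from $b_x=0$.

There are $t=n/2+O(1)$ ones, so lemma \ref{lem:schedule} yields
\[
\ln\left(2^nW_F(\sigma)\right)\geq\frac n{2k}\left(V-O(k^{-1/2})-O(n^{-1})\right)\enskip.
\]
The implied constants depend on the schedule only, which proves the first assertion. The second one follows from lemma \ref{lem:conservation}.
\end{proof}

\section{Majority versus Parity}

\subsection{A Family of Schedules}

For $0<\theta<1$ we consider
\begin{equation}\label{eq:family}
G(s)=\ln\left(\theta+(1-\theta)e^s\right)\enskip,\qquad g(s)=G'(s)=1-\theta e^{-G(s)}\enskip.
\end{equation}
Zeros are thus hidden slowly at first, and at a rate close to $1$ once few ones are still forced. We write $\Li(\theta)=\sum_{j\geq1}\theta^j/j^2$.

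\begin{fact}\label{fact:integrals}
For these functions,
\begin{gather*}
\int_0^\infty e^{-G}\,ds=\frac1\theta\ln\frac1{1-\theta}\enskip,\qquad\int_0^\infty Ge^{-G}\,ds=\frac{\Li(\theta)}\theta\enskip,\\
\int_0^\infty(g\ln g-g+1)\,ds=\ln\frac1{1-\theta}-\Li(\theta)\enskip.
\end{gather*}
\end{fact}

\begin{proof}
Take $G$ as the variable of integration, so that $ds=dG/(1-\theta e^{-G})$, and expand in powers of $\theta e^{-G}$. In the last integral the integrand becomes $\ln(1-\theta e^{-G})+\theta e^{-G}/(1-\theta e^{-G})$.
\end{proof}

As $L\to\infty$, the value of the schedule therefore tends to
\begin{equation}\label{eq:limit}
V(\theta,r)=\Li(\theta)+\left(\frac{r(1-\ln r)}\theta-1\right)\ln\frac1{1-\theta}\enskip.
\end{equation}

\subsection{Monotone Case}

\begin{thm}\label{thm:monotone}
Let $c<\pi/\sqrt{12\ln2}=1.089\ldots$ For large $n$, every monotone depth-three circuit computing Majority has size greater than $2^{c\sqrt n}$.
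\end{thm}

\begin{proof}
By equation \ref{eq:limit}, $V(\theta,1)$ tends to $\pi^2/6$ as $\theta\to1$. So there are schedules of value arbitrarily close to $\pi^2/6$. Apply theorem \ref{thm:weight} and lemma \ref{lem:circuit}, noting that $\pi^2/(6\ln4)=\pi^2/(12\ln2)$.
\end{proof}

\subsection{General Case}

To make the schedule safe we delay the zeros less and slow down the ones. The following lemma is a finite computation, which we carry out in the appendix.

\begin{lem}\label{lem:numbers}
Take $\theta=5/6$ and $r=0.73$. For $L$ large enough, the schedule of equation \ref{eq:family} is safe and has value greater than $1.415$.
\end{lem}

\begin{thm}\label{thm:main}
For large $n$, every depth-three circuit computing the Majority of $n$ bits has size greater than $2^{1.01\sqrt n}$. In particular, the depth-three complexity of Majority exceeds that of Parity by a factor $2^{\Omega(\sqrt n)}$.
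\end{thm}

\begin{proof}
By lemma \ref{lem:numbers} and theorem \ref{thm:weight}, the hypothesis of lemma \ref{lem:circuit} holds with $V=1.415$. Moreover $1.415/\ln4>1.0207>1.01^2$. The second assertion follows because Parity has circuits of size $O(n^{1/4}2^{\sqrt n})$ \cite{PPZ}.
\end{proof}

\begin{cor}\label{cor:width}
For all large enough $k$ and $n$, a disjunction of formulas of width at most $k$ that computes Majority contains at least $2^{1.02n/k}/n$ formulas.
\end{cor}

\begin{proof}
There is no wide clause, so all valuations are $k$-tame. By theorem \ref{thm:weight}, each formula accepts at most $2^{n-1.02n/k}$ valuations of level $\lceil n/2\rceil$. There are at least $2^n/n$ such valuations.
\end{proof}

\begin{rem*}
For Parity, $2^{\lceil n/k\rceil-1}$ formulas of width $k$ suffice: split the variables into blocks of size at most $k$ and fix the parity of each block. So for every large fixed $k$ the two functions are separated by a factor exponential in $n$.
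\end{rem*}

\subsection{An Upper Bound}

We finally show how much room is left. The idea of certifying a sum by comparing the shifted levels of different blocks is due to Lecomte and Ramakrishnan \cite{LR}. We only tune it for the constant: blocks are balanced beforehand, so that one family of tests is enough, and each shifted level may occur twice.

\begin{thm}\label{thm:upper}
Every symmetric function of $n$ bits has a depth-three circuit of size $2^{(c_1+o(1))\sqrt n}$, where $c_1=\sqrt{3\log_2e-3/2}=1.681\ldots$
\end{thm}

\begin{proof}
Let $q=\Theta(\sqrt n)$ be an integer, and put $\ell=\lceil n/(2q)\rceil$ and $\Delta=\lceil n^{1/3}\rceil$. We consider partitions of $X$ into $2q$ blocks of size $\ell$ or $\ell-1$, and write $|v|_i$ for the number of ones of $v$ in block $i$.
\begin{enumerate}
\item \emph{Formulas.} Given a partition and $z\in\mathbb Z^{2q}$, let $F_z$ state that the numbers $|v|_i+z_i$ all lie in $\{1,\dots,q\}$ and that no three of them are equal. Each condition involves at most three blocks. So, whatever $z$ is, $F_z$ can be written with clauses taken from a pool of at most $(2q)^32^{3\ell}$ clauses that depends on the partition only.

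In a solution of $F_z$ each number of $\{1,\dots,q\}$ occurs exactly twice. Hence all solutions have the same level $q(q+1)-\sum_iz_i$.

\item \emph{Partitions.} For a level $m$, put $\mu_m=\lfloor m\ell/n\rfloor$. A valuation $v$ of level $m$ is \emph{balanced} if every $|v|_i$ is within $\Delta$ of $\mu_m$. For a uniformly random partition, the mean of $|v|_i$ is within $1$ of $\mu_m$. By Hoeffding's inequality for sampling without replacement \cite{Hoeffding}, $v$ is unbalanced with probability at most $4qe^{-2(\Delta-1)^2/\ell}$, which is less than $1/2$ for large $n$. So there are $n+1$ partitions such that every valuation is balanced for one of them.

\item \emph{Shifts.} Fix one of these partitions and a level $m$. Draw the $z_i$ independently and uniformly among the integers of $[1-\mu_m-\Delta,\ q-\mu_m+\Delta]$. A balanced valuation of level $m$ satisfies $F_z$ with probability
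\[
\frac{(2q)!}{2^q(q+2\Delta)^{2q}}\geq\left(\frac2{e^2}\right)^qe^{-4\Delta}=:\eta\enskip.
\]
Since $2^ne^{-n}<1$, some $\lceil n/\eta\rceil$ shifts cover all these valuations. We discard the formulas that accept no valuation of level $m$. The remaining ones accept valuations of level $m$ only.
\end{enumerate}
We take the disjunction of the formulas obtained for all the partitions and all the levels accepted by the function. This circuit has $2^{q\log_2(e^2/2)+o(\sqrt n)}$ AND gates and at most $2^{3n/(2q)+o(\sqrt n)}$ clauses. Choosing $q$ to equalize the two exponents gives $c_1^2=\frac32\log_2(e^2/2)$.
\end{proof}

\section{Conclusion and Perspectives}

By transferring the weight of all valuations to the lowest solutions of a formula, we proved that Majority needs more than $2^{1.01\sqrt n}$ gates at depth three, and hence more than Parity. The gain over earlier bounds comes from delaying the zeros. The barriers show that enough of this gain survives in the presence of negative literals.

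The constant itself is only known to lie between $1.01$ and $1.69$. Part of the loss is due to lemma \ref{lem:schedule}, which treats a one as hidden as soon as its clock has rung, even if it was not forced at that time. Can this be avoided? Does the constant $\pi/\sqrt{12\ln2}$ of the monotone case hold for all circuits?

Other questions concern the upper bound. Can Majority, which has to reject only the levels below $n/2$, be computed more cheaply than the function that accepts level $n/2$ alone? And which symmetric function is the hardest at depth three?

\appendix

\section{Proof of Lemma \ref{lem:numbers}}

Here $r=0.73$ and $G(s)=\ln\frac{5+e^s}6$. We write $\phi(s)=e^{-G(s)}=6/(5+e^s)$.

\subsection{Value}

Euler's reflection formula gives
\[
\Li(5/6)=\frac{\pi^2}6-\ln\frac65\,\ln6-\Li(1/6)=1.14407\ldots
\]
Moreover $r(1-\ln r)=0.95973\ldots$ and $\ln6=1.79175\ldots$ By equation \ref{eq:limit}, $V(5/6,0.73)=1.4158\ldots$, so the value exceeds $1.415$ for large $L$. By fact \ref{fact:integrals} we also have
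\begin{equation}\label{eq:budget}
\int_0^\infty\phi G\,ds=\frac65\Li(5/6)>1.372\enskip.
\end{equation}

\subsection{Choice of the Barriers}

Put $P(s)=0.978s-1.083$ and $s_1=\ln7$. Let $s_2=1.083/0.248=4.366\ldots$, which is the point where $P(s)=rs$. We define
\[
N(s)=\begin{cases}
rs\,G(s)\,(1-\phi(s)) & \text{if }0\leq s\leq s_1\enskip;\\
P(s) & \text{if }s_1<s\leq s_2\enskip;\\
rs & \text{if }s>s_2\enskip.
\end{cases}
\]
The three ranges correspond to the three items of lemma \ref{lem:barriers}, with $R=rs$. The last item has no hypothesis, and we check the other two.
\begin{enumerate}
\item For $s\leq s_1$ we have $G(s)\leq\ln2<1$ and $rsG(s)\leq0.73\ln7\ln2<0.99$.

\item The function $G$ is convex, with $G(s_1)<0.7<0.8<P(s_1)$ and $G(s_2)<2.7<3.1<P(s_2)$. So $G\leq P$ on $[s_1,s_2]$.

The function $u/(1-e^{-u})=\frac u2+\frac u2\coth\frac u2$ is convex for $u>0$. Its tangent at $u=\ln5$ has slope $\frac54-\frac5{16}\ln5>0.747$ and intercept $\frac5{16}\ln^25>0.8094$. Hence on $[s_1,s_2]$,
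\[
\frac{P(s)}{1-e^{-P(s)}}\geq0.8094+0.747\,(0.978s-1.083)\geq0.73s\enskip.
\]
\end{enumerate}
So $N$ satisfies the first condition of safety.

\subsection{Integration}

On $[0,s_1]$ we have $\phi N=r\cdot sG\cdot\phi(1-\phi)$. The factor $sG(s)$ is convex. The factor $\phi(1-\phi)$ is increasing, because $\phi$ decreases from $1$ to $1/2$. On each interval $[\ln(j-1),\ln j]$ we bound the first factor by its chord and the second one by its value at the right end. Table \ref{tab:integral} gives the results. They add up to $0.1761$, so
\[
\int_0^{s_1}\phi N\,ds\leq0.73\cdot0.1761<0.129\enskip.
\]

\begin{table}[h]
\caption{\label{tab:integral}Bounds on $\int sG\,\phi(1-\phi)\,ds$ over $[\ln(j-1),\ln j]$. Decimals are rounded up.}
\centering
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$j$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$\\
\hline\hline
$sG$ at $s=\ln j$ & $0.1069$ & $0.3161$ & $0.5621$ & $0.8222$ & $1.0861$ & $1.3489$\\
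\hline
$\phi(1-\phi)$ at $s=\ln j$ & $6/49$ & $3/16$ & $2/9$ & $6/25$ & $30/121$ & $1/4$\\
\hline
bound on the integral & $0.0046$ & $0.0161$ & $0.0281$ & $0.0371$ & $0.0432$ & $0.0470$\\
\hline
\end{tabular}
\end{table}

For $a\geq s_1$ and $z=5e^{-a}$, we have
\[
A(a):=\int_a^\infty\phi\,ds=\frac65\ln(1+z)\enskip,\qquad
\Lambda(a):=\int_a^\infty(s-a)\,\phi\,ds=\frac65\sum_{j\geq1}\frac{(-1)^{j-1}z^j}{j^2}\enskip.
\]
The series is alternating with decreasing terms. At $a=s_1$ we have $z=5/7$, so $A(s_1)<0.6468$, and nine terms give $\Lambda(s_1)<0.7395$. At $a=s_2$ we have $0.063<z<0.064$, and two terms give $\Lambda(s_2)>0.074$.

Beyond $s_1$ we can write $N(s)=P(s_1)+0.978\,(s-s_1)-0.248\max(s-s_2,0)$, where $P(s_1)<0.8202$. Therefore
\[
\int_{s_1}^\infty\phi N\,ds<0.8202\cdot0.6468+0.978\cdot0.7395-0.248\cdot0.074<1.236\enskip.
\]

Altogether $\int_0^\infty\phi N\,ds<1.365$. By equation \ref{eq:budget}, $\int_0^L\phi N\,ds\leq\int_0^L\phi G\,ds$ for all large $L$, which is the second condition of safety. \qed

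\end{document}
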